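# Transverse Kähler–Einstein currents for foliations of arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Touzet proved that a codimension one foliation on a compact Kähler manifold, whose conormal bundle is pseudo-effective of numerical dimension one, carries a canonical transverse hyperbolic current. We prove the corresponding existence and uniqueness theorem in every codimension, with no assumption on the singularities of the foliation. On projective manifolds, when the conormal determinant is nef or has a birational Zariski decomposition, the current is a transverse Kähler–Einstein metric on a Zariski open set. If in addition a leaf is dense, this metric is modelled on a bounded symmetric domain.

## 1. Introduction

Throughout, $(X,\omega)$ is a connected compact Kähler manifold of dimension $n$, $1\le q\le n$, and $d=n-q$. We fix a pseudo-effective line bundle $L$, with class $\alpha=c_1(L)$, and a section
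$$0\neq\Omega\in H^0(X,\Omega^q_X\otimes L^{-1}).$$
The main example is $L=\det N^*_{\mathcal F}$, for a singular foliation $\mathcal F$ of codimension $q$.

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *psh weight* on $L$ is a singular metric $e^{-\varphi}$ with $\varphi$ locally plurisubharmonic. It defines a global $(q,q)$-form with bounded coefficients,
$$\eta_\varphi=i^{q^2}e^{\varphi}\,\Omega\wedge\overline\Omega .$$
Brackets $\langle\cdot\rangle$ denote non-pluripolar products of currents and positive products of classes [BEGZ]. The numerical dimension $\operatorname{nd}(\alpha)$ is the largest $k$ with $\langle\alpha^k\rangle\ne0$. We write $N(\alpha)$ for the negative part of the divisorial Zariski decomposition [Bo2], and $S_{ac}$ for the absolutely continuous part of a positive current $S$. The transverse Kähler–Einstein equation is
$$\langle(dd^c\varphi)^q\rangle=\eta_\varphi. \tag{KE}$$

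### Previous results

Demailly [De] proved that $\ker\Omega$ is integrable. By work of Mourougane and Boucksom, $\operatorname{nd}(\alpha)\le q$.

* **The case $q=1$.** Touzet's main theorem [To1, Théorème 1] says that if $\operatorname{nd}(\alpha)=1$, then $dd^c\varphi=[N(\alpha)]+\eta_\varphi$ has a unique solution. (If $\operatorname{nd}(\alpha)=0$, the only positive current in $\alpha$ is $[N(\alpha)]$.) This led to the classification in [To2]. It also led to the theorem of Pereira, Rousseau and Touzet that $X$ is not special when $\operatorname{nd}(\alpha)=1$ [PRT].
* **The case $q=n$.** Here (KE) is a Monge–Ampère equation in a big class. It is solved by the theory of [BEGZ], which extends the work of Aubin, Yau and Tsuji.
* **The case $1<q<n$.** Apart from fibrations, the metric results I know assume that the foliation is *regular* and *already has a smooth invariant transverse Kähler metric*. This is the setting of El Kacimi's transverse Calabi–Yau theorem [EK], of [PRT, Theorem E], and of the Claudon–Touzet structure theorem [CT].

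### New results

**Theorem A.** *Put $v=\langle\alpha^q\rangle\cdot\{\omega\}^d$. Then*
$$\lim_{\varepsilon\to0^+}\varepsilon^{-d}\operatorname{vol}(\alpha+\varepsilon\{\omega\})=\binom nq v. \tag{1}$$
*Equation (KE) has a psh solution if and only if $\operatorname{nd}(\alpha)=q$. In that case:*

1. *$\Omega$ defines a foliation $\mathcal F$ of codimension $q$.*
2. *There is exactly one solution $\varphi$ with minimal singularities.*
3. *The current $T=dd^c\varphi$ is $\mathcal F$-invariant, $T_{ac}$ has rank $q$ almost everywhere, and $T_{ac}^q=\eta_\varphi$.*
4. *Every solution $\varphi'$ satisfies $\varphi'\le\varphi$, with equality if and only if $\int_X\eta_{\varphi'}\wedge\omega^d=v$.*

For $q=1$, the current $T-[N(\alpha)]-\eta_\varphi$ is positive. It has mass zero because $\langle\alpha\rangle=\alpha-\{N(\alpha)\}$. So Theorem A contains Touzet's theorem. Formula (1) is particular to our setting, since volume growth does not compute $\operatorname{nd}$ for general classes [Le].

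For regularity we use the following condition.

**(Z)** There is a birational morphism $\pi:X'\to X$, with $X'$ smooth projective, such that $\pi^*\alpha-\{N(\pi^*\alpha)\}$ is nef.

On a projective manifold, (Z) holds if $L$ is nef. It also holds if $q=1$, by [To1].

**Theorem B.** *Suppose that $X$ is projective, $\operatorname{nd}(\alpha)=q$, and (Z) holds. Then $\varphi$ is real analytic on a nonempty Zariski open set $X^\circ\subset\{\Omega\neq0\}$. On $X^\circ$, the form $T$ is an invariant transverse Kähler metric with $\operatorname{Ric}T=-T$.*

**Theorem C.** *Suppose that the solution $\varphi$ of Theorem A is smooth on a nonempty Zariski open set $X^\circ\subset\{\Omega\ne0\}$, as in Theorem B. Suppose that some leaf of $\mathcal F$ is dense in a nonempty Euclidean open set. Then $(\mathcal F,T)|_{X^\circ}$ is transversely modelled on a bounded symmetric domain with its Kähler–Einstein metric.*

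Every bounded symmetric domain occurs; see [CT, §1.2].

A manifold is *numerically special* if, for every $q\ge1$, it has no pair $(L,\Omega)$ with $\operatorname{nd}(L)=q$. Such manifolds are special. Campana asked whether the converse holds, and [PRT] settles the case $q=1$.

**Corollary D.** *If $\operatorname{nd}(\alpha)=q$, every holomorphic map $f:\mathbb C^m\to X$ satisfies $f^*\Omega=0$. In particular, compact Kähler manifolds dominated by $\mathbb C^m$ are numerically special.*

**Corollary E.** *Assume that projective klt pairs of dimension at most $n$ with pseudo-effective log canonical class have good minimal models. Then every special projective $n$-fold is numerically special.*

The assumption of Corollary E holds for $n\le3$ [KMM]. Log abundance has recently been announced in [OAI]. I have not checked that work, so I keep the assumption explicit. It is used nowhere else. Theorem A holds in the full Kähler and pseudo-effective generality, but I prove smoothness only under the hypotheses of Theorem B.

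**Method.** Touzet's fixed point argument uses that $\eta_\varphi$ is itself a $(1,1)$-current, so it is confined to $q=1$. We solve Monge–Ampère equations in the classes $\alpha+\varepsilon\{\omega\}$ and let them collapse, in the spirit of [ST, Tos]. In those works one integrates along compact fibres, whereas our leaves may be dense. We use a cohomological mass inequality (Lemma 3) and convexity instead. For regularity, we show that $T$ has full Monge–Ampère mass on general complete intersections.

## 2. Pluripotential tools

Fix a smooth weight $\varphi_0$ on $L$, and put
$$\theta=dd^c\varphi_0,\qquad \eta_0=\eta_{\varphi_0},\qquad\mu=\eta_0\wedge\omega^d.$$
The measure $\mu$ has a smooth density, positive where $\Omega\ne0$. We use the following known facts.

**(P1)** Non-pluripolar products on $X$ are closed, positive, multilinear and local in the plurifine topology. They do not charge pluripolar sets [BEGZ, §1]. Total masses do not decrease when the currents are replaced by less singular ones in the same classes [DDL, Theorem 1.1]. In particular $\int\langle S^n\rangle\le\operatorname{vol}\{S\}$. The volume is continuous, and equals the top self-intersection on nef classes.

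**(P2)** For a closed positive $(1,1)$-current $S$, one has $S_{ac}^k\le\langle S^k\rangle$. For bounded potentials this follows from convolution and Fatou's lemma, and the general case follows by truncation and locality.

Conversely, suppose that $S$ has locally bounded potentials on an open set and $S^n\ge f\omega^n$ there. Then $S_{ac}^n\ge f\omega^n$ almost everywhere on that set. Indeed, the mixed inequality [Di] gives $S\wedge\gamma^{n-1}\ge(f\omega^n/\gamma^n)^{1/n}\gamma^n$ for positive definite constant forms $\gamma$. One takes absolutely continuous parts and optimizes over a countable dense set of $\gamma$.

**(P3)** Let $\theta'$ be a smooth form in a big class and let $c>0$. The equation $\langle(\theta'+dd^cu)^n\rangle=ce^u\mu$ has a solution with minimal singularities ([DDL, Theorem 4.23], [BEGZ, Theorem 4.1]).

Let $V_{\theta'}$ be the largest nonpositive $\theta'$-psh function. Suppose that $\theta'\le A\omega$, that $u$ has minimal singularities, and that $\langle(\theta'+dd^cu)^n\rangle\le A\operatorname{vol}\{\theta'\}\,\omega^n$. Then
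$$u-\sup u\ge V_{\theta'}-C,$$
where $C$ depends only on $(X,\omega,A)$. This is [DGG, §1.4] combined with Skoda's uniform integrability theorem.

**Lemma 1.** *Let $\{\theta'\}$ be big, and let $\mu'$ have a bounded, almost everywhere positive density. Let $u,w$ be $\theta'$-psh. Suppose that $\langle(\theta'+dd^cu)^n\rangle=e^u\mu'$ has mass $\operatorname{vol}\{\theta'\}$, and that $\langle(\theta'+dd^cw)^n\rangle\ge e^w\mu'$. Then $w\le u$.*

*Proof.* For all but countably many $t>0$, the set $\{w-t=u\}$ is $\mu'$-null. For such $t$, put $m=\max(w-t,u)$. Locality gives $\langle(\theta'+dd^cm)^n\rangle\ge e^m\mu'$. Hence $\int e^m d\mu'\le\operatorname{vol}\{\theta'\}=\int e^ud\mu'$. So $m=u$ almost everywhere, and therefore everywhere. Let $t\to0$. ∎

Set
$$c_\varepsilon=\binom nq\varepsilon^d,\qquad v_\varepsilon=c_\varepsilon^{-1}\operatorname{vol}(\alpha+\varepsilon\{\omega\}).$$
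For every closed positive current $S\in\alpha$ and every $\varepsilon>0$,
$$\int_X\langle S^q\rangle\wedge\omega^d\le v\le v_\varepsilon. \tag{2}$$
To see this, let $S_\delta\in\alpha+\delta\{\omega\}$ have minimal singularities. By definition, $v=\lim_{\delta\to0}\int\langle S_\delta^q\rangle\wedge\omega^d$. Comparing $S+\delta\omega$ with $S_\delta$ gives the first inequality. Expanding $\langle(S_\delta+\varepsilon\omega)^n\rangle$ gives the second.

## 3. A mass inequality

The first identity below is Demailly's [De]. We include a proof, close to the one in [To1, §1].

**Lemma 2.** *For every psh weight $\varphi$ on $L$,*
$$\partial\Omega+\partial\varphi\wedge\Omega=0,\qquad dd^c\varphi\wedge\Omega=0,\qquad d\eta_\varphi=0.$$
*Moreover, $\theta\wedge\eta_\varphi$ is $\bar\partial$-exact.*

*Proof.* We may assume $d\ge1$. Write $D_\varphi\Omega=\partial\Omega+\partial\varphi\wedge\Omega$. For a smooth local psh function $\varphi$,
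$$i\partial\bar\partial\eta_\varphi=i\partial\bar\partial\varphi\wedge\eta_\varphi+i^{(q+1)^2}e^\varphi D_\varphi\Omega\wedge\overline{D_\varphi\Omega}.$$
Apply this to local convolutions of the given weight, and use Fatou's lemma. For each smooth $\chi\ge0$ supported in a chart, we obtain
$$\int i\partial\bar\partial\chi\wedge\eta_\varphi\wedge\omega^{d-1}\ge c\int\chi\, e^\varphi|D_\varphi\Omega|^2\omega^n,$$
with $c=c(n,q)>0$. Summing over a partition of unity makes the left side zero. Hence $D_\varphi\Omega=0$.

Applying $\bar\partial$ gives the second identity. Conjugating gives $\bar\partial(e^\varphi\overline\Omega)=0$, so the real form $\eta_\varphi$ is closed. Finally, $D_{\varphi_0}\Omega\wedge e^\varphi\overline\Omega$ is a global form whose $\bar\partial$ is a nonzero constant times $\theta\wedge\eta_\varphi$. ∎

**Lemma 3.** *For every psh weight $\varphi$ on $L$, every $\varepsilon>0$, and every closed positive current $S\in\alpha+\varepsilon\{\omega\}$,*
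$$\int_X\eta_\varphi\wedge S_{ac}^d\le\varepsilon^d\int_X\eta_\varphi\wedge\omega^d .$$

*Proof.* Assume $d\ge1$, and suppose first that $S$ has analytic singularities. Take a Kähler modification $\pi$ with $\pi^*S=\beta+[E]$, where $\beta$ is smooth and semipositive and $E$ is an effective real divisor. Lemma 2 applies upstairs to $\eta=\pi^*\eta_\varphi$. Put
$$I_k=\int\eta\wedge\beta^k\wedge\pi^*\omega^{d-k}.$$
Fix $1\le k\le d$, and let $\gamma=\beta^{k-1}\wedge\pi^*\omega^{d-k}$. Since $\eta$ is closed and $\int\eta\wedge\pi^*\theta\wedge\gamma=0$, we have
$$I_k=\varepsilon I_{k-1}-\{E\}\cdot\{\eta\wedge\gamma\}.$$

We claim that the last intersection number is nonnegative. Let $s$ be the canonical section of a component of $E$, and let $\tau$ be the curvature of a smooth metric on its line bundle. Then
$$\tau+dd^c\log(|s|^2+\delta)\ge\frac{\delta}{|s|^2+\delta}\,\tau .$$
Integrate against $\eta\wedge\gamma$, which is closed, positive and bounded. As $\delta\to0$, dominated convergence gives $\int\tau\wedge\eta\wedge\gamma\ge0$, proving the claim. Thus $I_d\le\varepsilon^dI_0$, as required.

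In general, Demailly's regularization, in the form [Bo1, Theorem 2.4], gives positive currents $S_j\in\alpha+(\varepsilon+\delta_j)\{\omega\}$ with analytic singularities, such that $\delta_j\to0$ and $(S_j)_{ac}\to S_{ac}$ almost everywhere. Apply Fatou's lemma. ∎

## 4. Proof of Theorem A

Let $\bar v=\limsup_{\varepsilon\to0}v_\varepsilon\in[0,\infty]$. If $\bar v=0$, then (2) gives $v=0$ and (1) holds. In Steps 1–5 we assume $\bar v>0$.

**Step 1: the approximate equations.** By (P3), there is $u_\varepsilon$ with minimal singularities such that
$$\langle(\theta+\varepsilon\omega+dd^cu_\varepsilon)^n\rangle=c_\varepsilon e^{u_\varepsilon}\mu. \tag{3}$$
Thus $\int e^{u_\varepsilon}d\mu=v_\varepsilon$.

Choose $\varepsilon_j\to0$ with $v_{\varepsilon_j}\to\bar v$. Write $u_{\varepsilon_j}=w_j+s_j$, with $\sup w_j=0$ and $s_j\in\mathbb R$. After extraction, $w_j$ converges in $L^1$ to a $\theta$-psh function $w$. Then $e^{w_j}\to e^w$ in $L^1$, and
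$$e^{s_j}\longrightarrow\sigma:=\bar v\Big/\int e^wd\mu\in(0,\infty].$$
The normalized measures $e^{w_j}\mu/\int e^{w_j}d\mu$ have uniformly bounded densities. So (P3) gives
$$w_j\ge V_{\theta+\varepsilon_j\omega}-C\ge V_\theta-C.$$
Hence $T=\theta+dd^cw$ has minimal singularities.

**Step 2: a convex functional.** For a positive definite $(1,1)$-form $\beta$ at a point, put
$$Q(\beta)=\binom nq\frac{\eta_0\wedge\beta^d}{\beta^n}.$$
If $\beta=i\sum\lambda_ke_k\wedge\bar e_k$ and $e^{\varphi_0/2}\Omega=\sum_{|I|=q}a_Ie_I$, then
$$Q(\beta)=\frac1{q!}\sum_{|I|=q}\frac{|a_I|^2}{\prod_{k\in I}\lambda_k}. \tag{4}$$
Two positive definite forms can be diagonalized simultaneously, and each term of (4) is convex and nonincreasing in $\lambda$. So $Q$ is convex and nonincreasing. For semipositive $\beta$, define
$$Q_\delta(\beta)=Q(\beta+\delta\omega),\qquad Q(\beta)=\sup_{\delta>0}Q_\delta(\beta).$$
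Each $Q_\delta$ is bounded, continuous and convex.

Let $B_j=(\theta+\varepsilon_j\omega+dd^cw_j)_{ac}$. The function $w_j$ is locally bounded on the ample locus of its class. By (P2), $B_j^n\ge c_{\varepsilon_j}e^{w_j+s_j}\mu$ almost everywhere. Therefore
$$Q(B_j)\,e^{w_j+s_j}\mu\le\varepsilon_j^{-d}\,\eta_0\wedge B_j^d.$$
Multiply by $e^w$, and apply Lemma 3 to the weight $\varphi_0+w$:
$$\int Q(B_j)\,e^{w_j+w}d\mu\le e^{-s_j}\int e^wd\mu. \tag{5}$$

**Step 3: passage to the limit.** The forms $B_j$ are bounded in $L^1$. By Komlós's theorem [Ko], after extraction the means $\bar B_k=\frac1k\sum_{j\le k}B_j$ converge almost everywhere to a form $B$. Fatou's lemma, applied against positive test forms, gives $B\le T$. Hence $B\le T_{ac}$.

Fix $\delta>0$. Since $Q_\delta$ is bounded and $e^{w_j}\to e^w$ in $L^1$, inequality (5) gives
$$\limsup_j\int Q_\delta(B_j)e^{2w}d\mu\le\sigma^{-1}\int e^wd\mu .$$
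By convexity, the same bound holds for the means $\bar B_k$. By dominated convergence it holds for $B$, and by monotonicity it holds for $T_{ac}$. Letting $\delta\to0$, we get
$$\int Q(T_{ac})e^{2w}d\mu\le\sigma^{-1}\int e^wd\mu.$$
The left side is positive. So $\sigma<\infty$, and $\bar v<\infty$.

Put $u=w+\log\sigma$, $\varphi=\varphi_0+u$, $\nu=e^u\mu$ and $\Phi=e^uQ(T_{ac})$. We have proved
$$\int\Phi\,d\nu\le\nu(X)=\bar v. \tag{6}$$

**Step 4: the equation.** At almost every point we have $\Omega\ne0$ and $Q(T_{ac})<\infty$, and also $T_{ac}\wedge\Omega=0$ by Lemma 2. At such a point, diagonalize $T_{ac}$ in an $\omega$-unitary coframe, and let $J=\{k:\lambda_k>0\}$.

Suppose $a_I\ne0$. Finiteness in (4) forces $I\subset J$, and $T_{ac}\wedge\Omega=0$ forces $J\subset I$. So $T_{ac}$ has rank $q$, and $\Omega$ is a multiple of $e_J$. Formula (4) now gives
$$\eta_\varphi=\Phi\,T_{ac}^q .$$
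By (P2) and (2),
$$\int\Phi^{-1}d\nu=\int T_{ac}^q\wedge\omega^d\le\int\langle T^q\rangle\wedge\omega^d\le v\le\liminf_{\varepsilon\to0} v_\varepsilon\le\bar v. \tag{7}$$
Adding (6) and (7) yields
$$\int(\Phi+\Phi^{-1}-2)\,d\nu\le0.$$
Hence $\Phi=1$ almost everywhere, and all the inequalities in (7) are equalities. This proves (1). The positive current $\langle T^q\rangle-T_{ac}^q$ has mass zero, so
$$\langle T^q\rangle=T_{ac}^q=\eta_\varphi,\qquad\int\eta_\varphi\wedge\omega^d=v.$$

**Step 5: uniqueness and the foliation.** Let $\varphi'=\varphi_0+u'$ solve (KE). By multilinearity,
$$\langle(\theta+\varepsilon\omega+dd^cu')^n\rangle\ge c_\varepsilon\langle(dd^c\varphi')^q\rangle\wedge\omega^d=c_\varepsilon e^{u'}\mu.$$
Lemma 1 gives $u'\le u_\varepsilon$, and hence $u'\le u$. Equality holds exactly when $\int e^{u'}d\mu=v$. If $\varphi'$ has minimal singularities, this mass condition follows from (P1). This proves assertions 2 and 4.

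The form $\Omega$ is decomposable almost everywhere, hence everywhere. Its kernel is integrable because $\partial\Omega=-\partial\varphi\wedge\Omega$. Near a point where $\Omega\neq0$, write $\Omega=a\,dz$, with $dz=dz_1\wedge\dots\wedge dz_q$ and $a$ a holomorphic unit. Put $\psi=\varphi+\log|a|^2$ and $dV=i^{q^2}dz\wedge d\bar z$.

Lemma 2 gives $\partial\psi\wedge dz=0$. So $\psi$ depends only on $z_1,\dots,z_q$, and
$$T=dd^c\psi(z),\qquad\langle(dd^c\psi)^q\rangle=(dd^c\psi)_{ac}^q=e^\psi dV. \tag{8}$$
This proves assertions 1 and 3.

**Conclusion.** In all cases, $\operatorname{vol}(\alpha+\varepsilon\{\omega\})=O(\varepsilon^d)$. The proof of (2), with $q$ replaced by $k>q$, then shows that $\langle\alpha^k\rangle=0$. Thus $\operatorname{nd}(\alpha)=q$ if and only if $v>0$. If $v>0$, we have constructed a solution. Conversely, any solution forces $v>0$, by (2). ∎

## 5. Proof of Theorem B

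We need a standard regularity statement. Its proof uses Tsuji's barrier method [Ts].

**Lemma 4.** *Let $(Z,\omega)$ be a connected compact Kähler manifold of dimension $q$, and let $\vartheta$ be a smooth form in a nef class. Let $\rho\le0$ be smooth outside a proper analytic set $E$, tend to $-\infty$ along $E$, and satisfy $\vartheta+dd^c\rho\ge a\omega$ with $a>0$. Let $g=\sum b_k\log|\sigma_k|^2$, where $b_k>0$ and the $\sigma_k$ are nonzero holomorphic sections of Hermitian line bundles.*

*Suppose that $w$ is $\vartheta$-psh and that $\langle(\vartheta+dd^cw)^q\rangle=e^{w+g}\omega^q$ has mass $\{\vartheta\}^q$. Then $w$ is smooth on $U=Z\setminus(E\cup\{g=-\infty\})$.*

*Proof.* For $0<\delta\le1$, let $g_\delta=\sum b_k\log(|\sigma_k|^2+\delta)$. Then $g\le g_\delta\le C$ and $dd^cg_\delta\ge-C\omega$. Here and below, constants are independent of $\delta$. The Aubin–Yau theorem gives Kähler forms
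$$\omega_\delta=\vartheta+\delta\omega+dd^cw_\delta,\qquad\omega_\delta^q=e^{w_\delta+g_\delta}\omega^q.$$
Integration and compactness of normalized quasi-psh functions give $w_\delta\le C$. At a minimum of $w_\delta-\rho$ we have $\omega_\delta\ge a\omega$, so $w_\delta\ge-C$ at that point. Hence $w_\delta\ge\rho-C$ everywhere.

The equation gives $\operatorname{Ric}\omega_\delta\le C\omega$. The Aubin–Yau Laplacian inequality therefore gives
$$\Delta_{\omega_\delta}\log\operatorname{tr}_\omega\omega_\delta\ge-C\operatorname{tr}_{\omega_\delta}\omega.$$
Outside $E$ we also have $\Delta_{\omega_\delta}(w_\delta-\rho)\le q-a\operatorname{tr}_{\omega_\delta}\omega$.

Take $A=(C+1)/a$. The function $\log\operatorname{tr}_\omega\omega_\delta-A(w_\delta-\rho)$ attains its maximum outside $E$. At that point $\operatorname{tr}_{\omega_\delta}\omega\le Aq$, so the equation bounds $\operatorname{tr}_\omega\omega_\delta$ there. It follows that $\operatorname{tr}_\omega\omega_\delta\le Ce^{-A\rho}$ everywhere.

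The equations are thus uniformly elliptic on compact subsets of $U$. The Evans–Krylov estimate [Wa] and Schauder estimates bound all derivatives there. A subsequence converges in $L^1(Z)$ and in $C^\infty_{loc}(U)$ to a solution $w'$ of the same equation as $w$. Its mass is $\lim\int\omega_\delta^q=\{\vartheta\}^q$. Lemma 1 gives $w=w'$. ∎

*Proof of Theorem B.* Psh weights on $\pi^*L$ are pullbacks of psh weights on $L$, and neither side of (KE) charges proper analytic sets. So $\pi^*\varphi$ is the solution with minimal singularities on $X'$, and we may assume $X'=X$.

Write $\alpha=P+\{N\}$, with $N=N(\alpha)$ and $P$ nef. Then $S=T-[N]$ is a closed positive current in $P$. Embed $X$ in a projective space, and take for $\omega$ the Fubini–Study form in the hyperplane class. Since $\operatorname{vol}(\alpha+\varepsilon\{\omega\})\ge(P+\varepsilon\{\omega\})^n$, formula (1) gives
$$v\ge P^q\cdot\{\omega\}^d. \tag{9}$$

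Let $\mathbb G$ be the Grassmannian of linear subspaces $\Lambda_t$ of codimension $d$, and put $Z_t=X\cap\Lambda_t$. Let $\mathbb G^\circ$ be the nonempty Zariski open set where this intersection is transverse and connected, and $\Omega|_{Z_t}\not\equiv0$.

*Full mass on $Z_t$.* Fix $t\in\mathbb G^\circ$. Where $\Omega|_{Z_t}\ne0$, the functions $z_1,\dots,z_q$ of (8) are coordinates on $Z_t$. So $\varphi|_{Z_t}\not\equiv-\infty$, and in particular $Z_t\not\subset\operatorname{Supp}N$. Equation (8) gives
$$\langle(S|_{Z_t})^q\rangle=\eta_\varphi|_{Z_t}. \tag{10}$$
This holds first outside a proper analytic subset, and then on all of $Z_t$.

Let $m(t)$ be the mass of (10). Since $P$ is nef, $m(t)\le P^q\cdot\{\omega\}^d$. Crofton's formula, for the invariant probability measure on $\mathbb G$, gives
$$\int_{\mathbb G}m(t)\,dt=\int_X\eta_\varphi\wedge\omega^d=v.$$
By (9), $m(t)=P^q\cdot\{\omega\}^d=v>0$ for almost every $t$.

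Now $\eta_\varphi=e^u\eta_0$, and $e^u$ is a decreasing limit of continuous functions. So $m$ is upper semicontinuous on $\mathbb G^\circ$. Consequently $m(t)=(P|_{Z_t})^q>0$ for *every* $t\in\mathbb G^\circ$.

*A barrier in families.* Let $\mathcal Z=\{(x,t):x\in Z_t\}$, with projections $p_1$ and $p_2$. It is a Grassmann bundle over $X$. For $H$ ample on $\mathbb G$, the real divisor class $p_1^*P+p_2^*H$ is nef and has positive top self-intersection. By Kodaira's lemma, it is the sum of an ample class and the class of an effective real divisor $\mathcal E$. If $Z_t\not\subset\operatorname{Supp}\mathcal E$, restriction to $Z_t$ provides a barrier $\rho$ as in Lemma 4, singular only along $\mathcal E|_{Z_t}$.

Equation (10) has the form required in Lemma 4. The sections $\sigma_k$ are the equations of the components of $N$ and the section $\Omega|_{Z_t}$ of $K_{Z_t}\otimes L^{-1}$. Thus $\varphi|_{Z_t}$ is smooth near $x$ whenever $(x,t)$ belongs to
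$$W=\{(x,t)\in\mathcal Z\setminus\operatorname{Supp}\mathcal E:\ t\in\mathbb G^\circ,\ x\notin\operatorname{Supp}N,\ \Omega|_{T_xZ_t}\ne0\}.$$
This is a nonempty Zariski open set, and so is $X^\circ=p_1(W)$.

By (8), smoothness on one transversal through $x$ implies smoothness near $x$ in $X$. The equation $(dd^c\psi)^q=e^\psi dV$ then shows that $\psi$ is strictly psh in $z$ and that $\operatorname{Ric}T=-T$. Real analyticity follows from elliptic regularity. ∎

## 6. Proof of Theorem C

Let $M$ be the disjoint union of the transversals of a foliation atlas of $X^\circ$. It is a real analytic Kähler–Einstein manifold, on which holonomy acts by local holomorphic isometries.

The transverse metric need not be complete, so Molino's theory, which is used in [CT], is not available. Step 3 adapts the semisimplicity arguments of Nadel [Na] and Touzet [To3], with the following integration by parts in place of compactness.

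**Step 1: integration by parts.** *There is no family of smooth local functions $h$ on $M$ whose differentials glue to a holonomy invariant form of bounded norm, and which satisfy $\operatorname{tr}_Tdd^ch\ge1$.*

The current $\Theta=\langle T^{q-1}\rangle\wedge\omega^d$ is closed and positive on $X$. Choose $\rho\le0$, smooth on $X^\circ$, tending to $-\infty$ along $X\setminus X^\circ$, with $dd^c\rho\ge-C\omega$. Choose a smooth convex function $\kappa$, constant near $-\infty$, with $0\le\kappa'\le1$ and $\kappa''>0$ on $[-2,-1]$. The identity $\int dd^c(k\kappa(\rho/k))\wedge\Theta=0$ gives
$$\int_{\{-2k\le\rho\le-k\}}d\rho\wedge d^c\rho\wedge\Theta\le Ck.$$
Let $\chi_k=\chi(\rho/k)$, where $\chi$ is smooth and nondecreasing, equals $0$ on $(-\infty,-2]$, and equals $1$ on $[-1,\infty)$. Then $\chi_k$ has compact support in $X^\circ$, and $\int d\chi_k\wedge d^c\chi_k\wedge\Theta\le C/k$.

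Suppose that $h$ exists. The bound on $|dh|$ gives $\int dh\wedge d^ch\wedge\Theta\le Cv$. By Stokes and Cauchy–Schwarz,
$$\frac1q\int\chi_kT^q\wedge\omega^d\le\int\chi_k\,dd^ch\wedge\Theta=-\int d\chi_k\wedge d^ch\wedge\Theta\longrightarrow0.$$
But the left side tends to $v/q>0$.

**Step 2: local homogeneity.** Let $R$ be the curvature tensor of $M$. Each $U(q)$-invariant real polynomial in $(R,\nabla R,\dots,\nabla^kR)$ defines a real analytic function on $X^\circ$ that is constant on leaves. The given leaf stays connected after removal of the proper analytic subset lying outside $X^\circ$. So this function is constant on an open set, and hence on $X^\circ$.

Invariant polynomials separate $U(q)$-orbits. By compactness of $U(q)$, any two tangent spaces of $M$ are therefore related by a unitary map that matches all the $\nabla^kR$. By analyticity, this map is the differential of a local holomorphic isometry [KN, Chapter VI, Theorem 7.2].

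Thus $M$ is locally homogeneous. Its germs of Killing fields form a local system $\mathfrak g$ of finite-dimensional Lie algebras, spanning each tangent space [Si]. These fields are real holomorphic. Indeed, since $\operatorname{Ric}<0$, there are locally only finitely many parallel orthogonal complex structures, so a Killing flow fixes each of them.

**Step 3: $\mathfrak g$ is semisimple.** For $\xi\in\mathfrak g$, let $\zeta=\xi^{1,0}$, and define $b_\xi$ by $\mathcal L_\zeta T^q=b_\xi T^q$. In the coordinates (8), $b_\xi=\zeta\psi+\sum\partial_j\zeta^j$. Since $\xi$ preserves volume, $b_\xi$ is purely imaginary. Also $\bar\partial b_\xi=\iota_\zeta\partial\bar\partial\psi$. So the real function $f_\xi=\frac i{2\pi}b_\xi$ satisfies $df_\xi=\iota_\xi T$. The construction is intrinsic, and therefore
$$T(\xi,\xi')=\xi'f_\xi=f_{[\xi',\xi]}\qquad(\xi,\xi'\in\mathfrak g). \tag{11}$$

Suppose that the radical of $\mathfrak g$ is nonzero, and let $\mathfrak a$ be the last nonzero term of its derived series. It is abelian and is preserved by all local holomorphic isometries. Let $\xi_1,\dots,\xi_r$ be a local basis of $\mathfrak a$, and put $\zeta_j=\xi_j^{1,0}$.

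By (11), the Hermitian Gram matrix of the $\zeta_j$ is real. Hence the kernel of the evaluation map $\mathfrak a\otimes\mathbb C\to T_x^{1,0}M$ is stable under conjugation. It has constant dimension by homogeneity, and it varies holomorphically with $x$. It is therefore locally constant. Its real elements are then fields that vanish identically, so the kernel is zero.

We can thus define
$$h=\log|\zeta_1\wedge\dots\wedge\zeta_r|^2.$$
A change of basis adds a constant to $h$. So $dh$ is well defined and invariant under all local holomorphic isometries. In particular it is holonomy invariant and has constant norm.

Since $\operatorname{Ric}T=-T$, the bundle $\Lambda^rT^{1,0}M$ has mean curvature $-r\,\mathrm{Id}$. The Bochner inequality for a nonvanishing holomorphic section gives $\operatorname{tr}_Tdd^ch\ge r$. This contradicts Step 1.

**Step 4: the model.** Fix $x\in M$, and put $\lambda(\xi)=f_\xi(x)$. By (11), the isotropy algebra at $x$ is the coadjoint stabilizer of $\lambda$. It therefore generates a closed connected subgroup $H$ of the adjoint group $G$ of $\mathfrak g$. So $M$ is locally isomorphic to a homogeneous Kähler manifold $G/H$, with $G$ semisimple.

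By Borel's theorem [Bor], $G/H$ is a holomorphic fibre bundle over a bounded symmetric domain, and its fibre is a flag manifold. A fibre has trivial normal bundle, so its canonical bundle is the restriction of $K_{G/H}$, which is positive. Hence the fibre is a point.

Thus $G/H$ is a bounded symmetric domain. Its invariant volume form is a constant multiple of the Bergman volume form, so $T=-\operatorname{Ric}T$ is its Kähler–Einstein metric. Local holomorphic isometries of this domain extend to automorphisms, which gives the transverse structure. ∎

## 7. The corollaries

*Proof of Corollary D.* Suppose $f^*\Omega\not\equiv0$. Restricting to a suitable affine subspace, we may assume $m=q$. Write $f^*\eta_\varphi=e^\psi dV$. By (8), $\psi$ is a psh function on $\mathbb C^q$, not identically $-\infty$, and $(dd^c\psi)_{ac}^q=e^\psi dV$ almost everywhere.

By concavity of $\det^{1/q}$ and Jensen's inequality, any smooth convolution $\tilde\psi$ of $\psi$ satisfies $(dd^c\tilde\psi)^q\ge e^{\tilde\psi}dV$. On the ball of radius $r$, the function
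$$\psi_r=\log\frac{q!\,\big(\frac{q+1}{2\pi}\big)^q\,r^2}{(r^2-|z|^2)^{q+1}}$$
solves $(dd^c\psi_r)^q=e^{\psi_r}dV$ and tends to $+\infty$ at the boundary. As in the Ahlfors–Schwarz lemma, evaluating at a maximum of $\tilde\psi-\psi_r$ gives $\tilde\psi\le\psi_r$. Letting $r\to\infty$ gives $\tilde\psi\equiv-\infty$, a contradiction. ∎

*Proof of Corollary E.* Suppose that $X$ is projective and $\operatorname{nd}(\alpha)=q$. We must show that $X$ is not special.

By [LPT, §2], $\mathcal F=f^{-1}\mathcal G$ for a rational fibration $f:X\dashrightarrow Y$ and a foliation $\mathcal G$ on $Y$, such that no positive-dimensional subvariety through a very general point of $Y$ is tangent to $\mathcal G$. Note that $\dim Y\ge q>0$.

After birational modifications, we may assume that $f$ is a neat morphism of projective manifolds whose orbifold divisor
$$\Delta=\sum_D(1-1/m_D)D$$
has simple normal crossing support. Here $m_D$ is the least multiplicity of a component of $f^*D$ dominating $D$. By [Ca, §§1–2], it suffices to prove that $K_Y+\Delta$ is big.

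Let $\Omega_Y$ be the twisted $q$-form that defines $\mathcal G$ and has no divisorial zeros. By (8) and connectedness of the fibres, over a Zariski open subset of $Y$ we have
$$\eta_\varphi=f^*\big(i^{q^2}e^\chi\,\Omega_Y\wedge\overline{\Omega_Y}\big),$$
where $\chi$ is a psh weight on $\det N^*_{\mathcal G}$. By Theorem A, the kernel of $(dd^c\chi)_{ac}$ is $T_{\mathcal G}$ almost everywhere.

Let $D\subset Y$ be a prime divisor. At a general point of a component of $f^*D$ that dominates $D$ and has multiplicity $m_D$, the map is $f(x)=(x_1^{m_D},x_2,\dots,x_{\dim Y})$. There $|f^*\Omega_Y|\ge c|x_1|^{m_D-1}$. Since $\eta_\varphi$ is bounded, $\chi+(1-1/m_D)\log|y_1|^2$ is bounded above. Consequently $\chi+\log|s_\Delta|^2$ extends to a psh weight on $\det N_{\mathcal G}^*+\Delta$, first in codimension one and then everywhere.

The class $K_{\mathcal G}$ is pseudo-effective. Otherwise, by [CP], a rational curve tangent to $\mathcal G$ would pass through a general point. Since $K_Y=K_{\mathcal G}+\det N^*_{\mathcal G}$, we obtain a closed positive current $R\in c_1(K_Y+\Delta)$ with
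$$\ker R_{ac}\subset T_{\mathcal G}\quad\text{almost everywhere}. \tag{12}$$

By assumption, $(Y,\Delta)$ has a good minimal model. So there are a resolution $\pi:Y'\to Y$, a fibration $g:Y'\to V$, and an ample $\mathbb Q$-divisor $A$ on $V$ with
$$\pi^*(K_Y+\Delta)\sim_{\mathbb Q}g^*A+E,$$
where $E$ is the negative part of the left side. The current $\pi^*R-[E]$ is positive and lies in $c_1(g^*A)$. Its potentials are therefore constant on the compact fibres of $g$.

By (12), the general fibres of $g$ are tangent to $\mathcal G$, so they are points. Hence $K_Y+\Delta$ is big. ∎

## References

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).

[Bo1] S. Boucksom, *On the volume of a line bundle*, Internat. J. Math. 13 (2002).

[Bo2] S. Boucksom, *Divisorial Zariski decompositions on compact complex manifolds*, Ann. Sci. ÉNS 37 (2004).

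[Bor] A. Borel, *Kählerian coset spaces of semisimple Lie groups*, Proc. Nat. Acad. Sci. USA 40 (1954).

[Ca] F. Campana, *Orbifolds, special varieties and classification theory*, Ann. Inst. Fourier 54 (2004).

[CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).

[CT] B. Claudon, F. Touzet, *Structure of Kähler foliations with negative transverse Ricci curvature*, arXiv:2301.06473.

[DDL] T. Darvas, E. Di Nezza, C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE 11 (2018).

[De] J.-P. Demailly, *On the Frobenius integrability of certain holomorphic p-forms*, in Complex Geometry, Springer, 2002.

[DGG] E. Di Nezza, V. Guedj, H. Guenancia, *Families of singular Kähler–Einstein metrics*, J. Eur. Math. Soc. 25 (2023); arXiv:2003.08178.

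[Di] S. Dinew, *An inequality for mixed Monge–Ampère measures*, Math. Z. 262 (2009).

[EK] A. El Kacimi-Alaoui, *Opérateurs transversalement elliptiques sur un feuilletage riemannien et applications*, Compositio Math. 73 (1990).

[KMM] S. Keel, K. Matsuki, J. McKernan, *Log abundance theorem for threefolds*, Duke Math. J. 75 (1994).

[KN] S. Kobayashi, K. Nomizu, *Foundations of Differential Geometry*, vol. I, 1963.

[Ko] J. Komlós, *A generalization of a problem of Steinhaus*, Acta Math. Acad. Sci. Hungar. 18 (1967).

[Le] J. Lesieutre, *Notions of numerical Iitaka dimension do not coincide*, J. Algebraic Geom. 31 (2022).

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math. 213 (2018).

[Na] A. Nadel, *Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle*, Ann. of Math. 132 (1990).

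[OAI] OpenAI, *Log abundance in characteristic zero*, preprint, September 2026, as cited in arXiv:2611.41013.

[PRT] J. V. Pereira, E. Rousseau, F. Touzet, *Numerically nonspecial varieties*, Compositio Math. 158 (2022); arXiv:2106.12275.

[Si] I. M. Singer, *Infinitesimally homogeneous spaces*, Comm. Pure Appl. Math. 13 (1960).

[ST] J. Song, G. Tian, *Canonical measures and Kähler–Ricci flow*, J. Amer. Math. Soc. 25 (2012).

[To1] F. Touzet, *Uniformisation de l'espace des feuilles de certains feuilletages de codimension un*, Bull. Braz. Math. Soc. 44 (2013).

[To2] F. Touzet, *On the structure of codimension 1 foliations with pseudoeffective conormal bundle*, arXiv:1404.6985.

[To3] F. Touzet, *Structure des feuilletages kähleriens en courbure semi-négative*, arXiv:0908.4263.

[Tos] V. Tosatti, *Adiabatic limits of Ricci-flat Kähler metrics*, J. Differential Geom. 84 (2010).

[Ts] H. Tsuji, *Existence and degeneration of Kähler–Einstein metrics on minimal algebraic varieties of general type*, Math. Ann. 281 (1988).

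[Wa] Y. Wang, *On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations*, Math. Res. Lett. 19 (2012).
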